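\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=3.3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Static vortices from the Ginzburg--Landau flow]{Static vortices from the Ginzburg--Landau flow at arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the behavior, as $t\to\infty$, of the gradient flow of the Ginzburg--Landau energy
$$E(u,\nabla)=\int_{\R^2}\Big(|\nabla u|^2+|F_\nabla|^2+\frac{\lambda}{4}(1-|u|^2)^2\Big).$$
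For $0<\lambda\le1$ we show that every solution of finite energy converges to a static one, with no energy escaping to infinity. At the self-dual coupling $\lambda=1$, the limit solves the first order vortex equations and is approached exponentially fast. This was known for data of almost minimal energy.

For $\lambda=1$ we also prove convergence for the gauge group $U(r)$, and we extend to this group Taubes's theorem on the equivalence of the first and second order equations. These results rest on a matrix form of the discrepancy estimate used by Pigati and Stern.
\end{abstract}

\maketitle

\section{Introduction}

The static theory of self-dual vortices in the plane goes back to Taubes and Jaffe--Taubes \cite{Tau,JT}. Consider the Ginzburg--Landau, or abelian Higgs, energy
\begin{equation}\label{gl}
E(u,A):=\int_{\R^2}\Big(|\nabla u|^2+|dA|^2+\frac\lambda4(1-|u|^2)^2\Big),\qquad\nabla=d-iA.
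\end{equation}
When $\lambda=1$, a pair of degree $N$ has energy at least $2\pi|N|$, and equality holds exactly for solutions of the first order vortex equations. Taubes proved that there are no other critical points of finite energy. One therefore expects the gradient flow of $E$, that is, the time-dependent Ginzburg--Landau system, to cancel vortices against antivortices until a minimizer is left.

Demoulini and Stuart \cite{DS} studied this flow in the plane and proved convergence for nearly self-dual data. Recently Zhao \cite{Zha} proved convergence when the initial energy is close to $2\pi|N|$. On bounded domains and closed surfaces, convergence for large data follows from the \L ojasiewicz--Simon inequality \cite{Sim}; see \cite{FT,Tra}. To our knowledge, the problem in the plane has remained open for data of arbitrary energy.

The difficulty is the lack of compactness. A vortex and an antivortex far from each other solve the static equations up to an exponentially small error. So the Palais--Smale condition fails at every level $2\pi(|N|+2k)$, $k\ge1$, and Taubes's theorem does not prevent the flow from breaking into clusters which drift apart forever. Our first result rules this out, both for $\lambda=1$ and in the whole type I range $\lambda<1$. By a \emph{finite energy solution} we mean a smooth solution of the flow \eqref{flow} on $\R^2\times(0,\infty)$ whose energy is bounded in time.

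\begin{thm}\label{thm.gl}
Let $0<\lambda\le1$, and let $U(t)=(u(t),A(t))$ be a finite energy solution of the gradient flow of \eqref{gl}, of degree $N$. Then there is a static solution $U_\infty$ of degree $N$ such that, as $t\to\infty$,
$$E(U(t))\to E(U_\infty),\qquad\|U(t)-U_\infty\|_{H^k}\to0\quad\text{for every }k.$$
If $\lambda=1$, then $U_\infty$ solves the first order equations, $E(U_\infty)=2\pi|N|$, and the convergence is exponential.
\end{thm}

Sobolev norms are computed with the connection at any fixed positive time. No translation or change of gauge is applied to $U(t)$, and no rate of spatial decay is assumed. For $\lambda=1$ and $N=0$, the theorem implies that all zeros of $u$ disappear in finite time.

The self-dual part of the argument works equally well for the nonabelian vortex model of \cite{BDW,HT,ABEKY}. Here $A$ is a $U(r)$ connection, $u$ takes values in the complex $r\times s$ matrices, with $s\ge r$, and
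\begin{equation}\label{na}
E(u,A):=\int_{\R^2}\Big(|\nabla u|^2+|F_\nabla|^2+\frac\lambda4|1-uu^*|^2\Big).
\end{equation}
For $\lambda=1$ there are again first order equations, recalled in \eqref{vort}, whose solutions we call \emph{vortices} or \emph{antivortices} according to the sign. Nonabelian models can have static solutions which do not come from first order equations, as Taubes showed for monopoles \cite{Tau2}. For \eqref{na} all static solutions are built from first order ones.

\begin{thm}\label{thm.static}
Let $\lambda=1$ and $s\ge r$. A smooth pair $(u,A)$ of finite energy is critical for \eqref{na} if and only if the bundle has a parallel orthogonal splitting $L^+\oplus L^-$ such that the components $u^+$ and $u^-$ of $u$ are respectively a vortex and an antivortex, and
\begin{equation}\label{orth}
u^+(u^-)^*=0,\qquad(\nabla u^+)(u^-)^*=0.
\end{equation}
If $s=r$, the pair is the direct sum of $u^+$ and $u^-$ with respect to a constant orthogonal splitting of $\C^s$, and its energy is an integer multiple of $2\pi$.
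\end{thm}

One of the summands may be zero. In particular, a critical pair with irreducible connection solves the first order equations.

\begin{thm}\label{thm.na}
Let $\lambda=1$ and $s=r$. Every finite energy solution of the gradient flow of \eqref{na} converges, in energy and in every $H^k$, to a direct sum of a vortex and an antivortex. If the limit has energy $2\pi|N|$, where $N$ is the degree, the convergence is exponential.
\end{thm}

The main idea comes from the work of Pigati and Stern \cite{PS} on minimal submanifolds. At self-dual coupling the curvature and the function $\frac12(1-|u|^2)$ satisfy Bochner identities with the same linear part, so the maximum principle bounds their difference, the \emph{discrepancy}. Inserted in the inner variation formula, this bound gives a sign to the one term that obstructs monotonicity. The static planar case of the bound is in \cite{JT}. A parabolic version was used by Parise, Pigati and Stern \cite{PPS} to construct Brakke flows, following Ilmanen \cite{Ilm}.

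In \cite{PS} this mechanism controls the energy at small scales, whereas we use it at infinity. We show that the discrepancy bound holds as an inequality between Hermitian matrices, up to an error which the flow damps exponentially. In two dimensions the term it controls is the whole trace of the stress-energy tensor. Hence a truncated second moment of the energy stays bounded for all time, and nothing can escape. (Weighted energy identities of this kind are familiar for the flow without magnetic field; see, e.g., \cite{BCPS}.) For $\lambda<1$ the magnetic field decays faster than $1-|u|$, and we can replace this argument with a direct energy comparison.

\begin{remark}
For $\lambda>1$, well separated vortices of the same sign repel \cite{GS}, and convergence is not to be expected. For $\lambda<1$ we do not identify the limit beyond the fact that it is static. Where exponential convergence is not claimed, the proof gives an algebraic rate.
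\end{remark}

\subsection{Organization of the paper}
Section \ref{sec.eq} fixes notation. In Section \ref{sec.boch} we derive the Bochner identities, the local estimates and the discrepancy bound. Section \ref{sec.inner} treats inner variations and proves Theorem \ref{thm.static}. In Section \ref{sec.conf} we show that the energy is confined when $\lambda=1$. Section \ref{sec.loj} establishes a gradient inequality along the flow, from which Theorems \ref{thm.gl} and \ref{thm.na} are deduced in Section \ref{sec.conv}.

\section{The Yang--Mills--Higgs flow on \texorpdfstring{$U(r)$}{U(r)} bundles}\label{sec.eq}

Fix $1\le r\le s$ and $0<\lambda\le1$. We write $\nabla_j=\partial_j-iA_j$, with $A_1,A_2$ Hermitian $r\times r$ matrices, which act on endomorphisms by commutators. The curvature is the Hermitian matrix $B$ defined by $[\nabla_1,\nabla_2]=-iB$. We set $\Delta:=\nabla_j\nabla_j$, $\ang{X,Y}:=\operatorname{Re}\tr(X^*Y)$ and $\{X,Y\}:=XY+YX$. The symbol $\eps_{jk}$ is antisymmetric with $\eps_{12}=1$, and $\cb_\rho(x)$ denotes a disk. Let
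$$w:=\tfrac12(1-uu^*),\qquad J_k:=\tfrac1{2i}(\nabla_ku\,u^*-u\,\nabla_ku^*),\qquad e:=|\nabla u|^2+|B|^2+\lambda|w|^2.$$
The gradient flow of $\frac12E$ for the pair $U=(u,A)$ is
\begin{equation}\label{flow}
\dot u=\Delta u+\lambda wu,\qquad\dot A_k=J_k-\eps_{kj}\nabla_jB.
\end{equation}

Put $D_\pm:=\nabla_1\pm i\nabla_2$ and $\psi:=i(\nabla_1u\,\nabla_2u^*-\nabla_2u\,\nabla_1u^*)$. Expanding the definitions gives
\begin{equation}\label{alg}
D_\pm u\,(D_\pm u)^*=\nabla_ku\,\nabla_ku^*\mp\psi,\qquad\nabla_1J_2-\nabla_2J_1=\psi-\tfrac12\{uu^*,B\}.
\end{equation}
For $\lambda=1$ we introduce the \emph{discrepancy matrices} $\xi_\pm:=w\mp B$. A pair is a vortex (upper sign) or an antivortex (lower sign) if
\begin{equation}\label{vort}
D_\pm u=0,\qquad\xi_\pm=0.
\end{equation}
Such a pair is static, because $D_\mp D_\pm u=\Delta u\pm Bu$ and because $D_\pm u=0$ implies $J_k=\pm\eps_{kj}\nabla_jw$.

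Suppose that $s=r$, that the energy is finite and that $w\to0$ at infinity. The degree $N$ is the winding number of $\det u$ on large circles. There
$$|d\arg\det u-\tr A-\tr J|\le C|w||\nabla u|,$$
while $\tr\psi+2\ang{w,B}=\curl(\tr A+\tr J)$ by \eqref{alg}. Integrating over disks along whose boundaries $\int e\to0$, we obtain for $\lambda=1$ the Bogomolny formula
\begin{equation}\label{bog}
E=\pm2\pi N+\int_{\R^2}\big(|D_\pm u|^2+|\xi_\pm|^2\big).
\end{equation}

\section{Bochner identities and the discrepancy matrices}\label{sec.boch}

Along \eqref{flow} we have $\dot B=\nabla_1\dot A_2-\nabla_2\dot A_1$ and the commutation rule
\begin{equation}\label{comm}
[\partial_t-\Delta,\nabla_k]=-iJ_k-2i\eps_{kj}B\nabla_j.
\end{equation}
Together with \eqref{alg}, these give
\begin{align}
(\partial_t-\Delta)w&=-\tfrac\lambda2\{uu^*,w\}+\nabla_ku\,\nabla_ku^*,\label{bw}\\
(\partial_t-\Delta)B&=-\tfrac12\{uu^*,B\}+\psi,\label{bB}\\
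(\partial_t-\Delta)\nabla_ku&=-\tfrac{1+\lambda}2\nabla_ku\,u^*u+\tfrac{1-\lambda}2u\,\nabla_ku^*\,u+\lambda w\nabla_ku-2i\eps_{kj}B\nabla_ju.\label{bu}
\end{align}
Since $|\ang{u\nabla_ku^*u,\nabla_ku}|\le|\nabla_ku\,u^*|^2$, it follows that
\begin{equation}\label{be}
(\partial_t-\Delta)e\le-2\lambda\big(|\nabla u\,u^*|^2+|Bu|^2+\lambda|wu|^2\big)+Ce^{3/2}.
\end{equation}
When $s=r$, both $uu^*$ and $u^*u$ differ from the identity by $O(|w|)$, so that
\begin{equation}\label{gap}
(\partial_t-\Delta)e\le-2\lambda e+C_0e^{3/2}.
\end{equation}
The exponent $3/2$ is subcritical in the plane. This yields the following estimates for $\Phi:=(\nabla u,B,w)$, with no smallness assumption.

\begin{lem}\label{local}
If $U$ is a smooth solution on $\R^2\times[t-\tau,t]$ with energy at most $\Lambda$, then for all $k\ge0$ and $x\in\R^2$
$$|\nabla^k\Phi|^2(x,t)\le C(k,\Lambda,\tau)\int_{t-\tau}^t\int_{\cb_1(x)}e.$$
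\end{lem}

\begin{proof}
On the cylinder in question, let $d$ be the parabolic distance from the parabolic boundary. Let $e_0$ be the value of $e$ at a maximum point of $d^4e$, and suppose $d^4e_0\ge16$ there. On the backward cylinder of radius $\rho=e_0^{-1/4}$ about this point we have $e\le16e_0$, hence $(\partial_t-\Delta)e\le C\rho^{-2}e$ by \eqref{be}. The mean value inequality gives $e_0\le C\rho^{-2}\Lambda$, that is, $e_0\le C\Lambda^2$. In either case $d^4e\le C(\Lambda)$.

On smaller cylinders $e$ and $|u|$ are therefore bounded, \eqref{be} becomes a linear inequality, and the case $k=0$ follows from the mean value inequality. Once the derivatives of order less than $k$ are bounded, \eqref{comm}--\eqref{bu} give
$$(\partial_t-\Delta)|\nabla^k\Phi|^2\le-|\nabla^{k+1}\Phi|^2+C\sum_{l\le k}|\nabla^l\Phi|^2.$$
The inequality of order $k-1$, integrated against a cutoff, bounds the space-time integral of $|\nabla^k\Phi|^2$. The one of order $k$ then gives the pointwise bound, and we conclude by induction.
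\end{proof}

From now on $U$ is a finite energy solution, possibly static, with time shifted so that it is defined for $t>-2$. Constants may depend on $U$, and $\|\cdot\|$ is the $L^2$ norm. By the lemma, each $\nabla^k\Phi$ is bounded in $L^2\cap L^\infty$, uniformly for $t\ge0$, and tends to zero at spatial infinity at each time.

\begin{remark}
A finite energy solution issues from any smooth pair $U_0$ with all $\nabla^k\Phi\in L^2$. Indeed, write $U=U_0+(v,a)$ and add to \eqref{flow} the infinitesimal gauge transformation generated by $\nabla^0_ja_j$. The result is a semilinear heat system for $(v,a)$, solvable for a short time in all $H^k$, and an ordinary differential equation undoes the change of gauge. The energy decreases, so Lemma \ref{local} bounds $\dot U$ in all $H^k$ and the solution continues for all time.
\end{remark}

Next, the set $Z:=\{|w|>\frac14\}$ has area at most $16E/\lambda$, and $uu^*\ge\frac12$ outside it. By the Kato and Ladyzhenskaya inequalities, any field $\eta$ of class $H^1$ satisfies
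$$\int_Z|\eta|^2\le|Z|^{1/2}\|\eta\|_{L^4}^2\le C\|\eta\|\|\nabla\eta\|.$$
Hence, for Hermitian fields $\eta$ and (if $s=r$) for fields $\alpha$ of the same type as $u$,
\begin{equation}\label{coer}
c\|\eta\|^2\le\|\nabla\eta\|^2+\|\eta u\|^2,\qquad c\|\alpha\|^2\le\|\nabla\alpha\|^2+\|\alpha u^*\|^2,
\end{equation}
with $c>0$ independent of time.

Now let $\lambda=1$. The linear parts of \eqref{bw} and \eqref{bB} coincide, and \eqref{alg} gives the key identity
\begin{equation}\label{bxi}
(\partial_t-\Delta)\xi_\pm+\tfrac12\{uu^*,\xi_\pm\}=D_\pm u\,(D_\pm u)^*\ge0.
\end{equation}
Write $\xi_\pm=p_\pm-n_\pm$ for the spectral decomposition into positive and negative parts.

\begin{prop}\label{disc}
If $\lambda=1$, then $\|n_\pm(t)\|\le C\exp(-ct)$ and
\begin{equation}\label{balance}
\int_{\R^2}\big(|B|^2-|w|^2\big)^+\le C\exp(-ct).
\end{equation}
In particular, $\xi_\pm\ge0$ for static solutions.
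\end{prop}

\begin{proof}
We drop the subscript. The matrix $n$ is the nearest point to $-\xi$ in the convex cone of nonnegative matrices, and this projection commutes with unitary conjugation. Therefore $\ang{\nabla\xi,\nabla n}\le-|\nabla n|^2$ and $\ang{\dot\xi,n}=-\frac12\partial_t|n|^2$ almost everywhere. Also $\xi n=n\xi=-n^2$. Pairing \eqref{bxi} with $n\ge0$ and integrating, we get
$$\frac12\frac d{dt}\|n\|^2+\|\nabla n\|^2+\|nu\|^2\le0,$$
and \eqref{coer} gives the decay. Since nonnegative matrices have nonnegative inner product,
$$|w|^2-|B|^2=\ang{\xi_+,\xi_-}\ge-|p_+||n_-|-|n_+||p_-|,$$
and \eqref{balance} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Inner variations and static solutions}\label{sec.inner}

Define the stress-energy tensor and the energy flux by
$$T_{jk}:=(e-2|B|^2)\delta_{jk}-2\ang{\nabla_ju,\nabla_ku},\qquad P_k:=\ang{\dot u,\nabla_ku}+\eps_{kj}\ang{\dot A_j,B}.$$
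Using $\ang{\nabla_ju,[\nabla_k,\nabla_j]u}=-\eps_{kj}\ang{B,J_j}$ and \eqref{flow}, one finds
\begin{equation}\label{stress}
\partial_te=-2|\dot U|^2+2\partial_kP_k,\qquad\partial_jT_{jk}=-2P_k,\qquad T_{11}+T_{22}=2(\lambda|w|^2-|B|^2).
\end{equation}
Set
$$\sigma(t):=\|\dot U(t)\|,\qquad E_\infty:=\lim_{t\to\infty}E(U(t)).$$
Then $\frac d{dt}E=-2\sigma^2$. By Lemma \ref{local} the integrable function $\sigma^2$ is Lipschitz, so $\sigma\to0$. All covariant derivatives of $\dot U$ are bounded in $L^2$, so interpolation and the Sobolev embedding give
\begin{equation}\label{interp}
\|\nabla^k\dot U\|_{L^2\cap L^\infty}\le C(k,\kappa)\,\sigma^{1-\kappa}\quad\text{for all }k\ge0,\ 0<\kappa<1.
\end{equation}

We also record a compactness property. Choose the gauge in which $A_1=0$ everywhere and $A_2=0$ on $\{x_1=0\}$. Then $\partial_1A_2=B$, so the bounds on $\nabla^k\Phi$ inductively give local bounds on all derivatives of $U$. Consequently, for any $t_j\to\infty$ and $x_j\in\R^2$, a subsequence of $U(x_j+\cdot,t_j)$ converges in $C^\infty_{loc}$, up to gauge, to a static solution of finite energy.

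For static solutions, \eqref{stress} and Proposition \ref{disc} already lead to the classification. The middle step is Hamilton's strong maximum principle for systems \cite{Ham}, whose proof we repeat in our setting.

\begin{proof}[Proof of Theorem \ref{thm.static}]
Let $U$ be critical. Testing $\partial_jT_{jk}=0$ against $\chi(x/R)x_k$, for a cutoff $\chi$, and letting $R\to\infty$, we get
$$0=\int_{\R^2}(|w|^2-|B|^2)=\int_{\R^2}\ang{\xi_+,\xi_-}.$$
As $\xi_\pm\ge0$, this forces $\xi_+\xi_-=0$ everywhere.

We claim that $\xi=\xi_\pm$ has constant rank. Let $m_k\ge0$ be the sum of its $k$ smallest eigenvalues. Given $x_0$, take the projection $\Pi$ onto corresponding eigenvectors at $x_0$, and extend it by radial parallel transport. Then $\tr(\Pi\xi)\ge m_k$, with equality at $x_0$. At that point \eqref{bxi} gives
$$\Delta\tr(\Pi\xi)=\tr(\Pi\Delta\xi)\le\tr(uu^*\Pi\xi)\le Cm_k.$$
Thus $\Delta m_k\le Cm_k$ in the barrier sense. By the strong maximum principle \cite{Cal}, $m_k$ is either positive everywhere or identically zero, which proves the claim.

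Let $v$ be a smooth local section of $\ker\xi$. Then $(\nabla\xi)v=-\xi\nabla v$, and \eqref{bxi} gives
$$0=\Delta\ang{\xi v,v}=\ang{(\Delta\xi)v,v}-2\ang{\xi\nabla_kv,\nabla_kv}=-|(D_\pm u)^*v|^2-2\ang{\xi\nabla_kv,\nabla_kv}.$$
Hence $\ker\xi_\pm$ is parallel and $D_\pm u$ has no component in it. Set $L^+:=\ker\xi_+$ and $L^-:=\operatorname{im}\xi_+\subseteq\ker\xi_-$. This splitting is parallel, so $B$ is block diagonal, and so is $w=\xi_++B$. It follows that $u^\pm$ solves \eqref{vort} with the corresponding sign. Moreover,
\begin{equation}\label{block}
\nabla_ku\,u^*=-\nabla_kw+iJ_k=-\nabla_kw+i\eps_{kj}\nabla_jB
\end{equation}
is block diagonal as well, and we obtain \eqref{orth}. Conversely, \eqref{orth} makes $w$ and $J$ block diagonal, so the static equations split into those for $u^+$ and $u^-$.

Finally, let $s=r$ and let $\Pi$ now be the projection onto $L^+$. Outside a large disk $u$ is invertible, and $Q:=u^{-1}\Pi u$ is an orthogonal projection, since $\Pi$ commutes with $uu^*$. By \eqref{block},
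$$dQ=u^{-1}[\Pi,\nabla u\,u^{-1}]u=0.$$
The fields $u^+(1-Q)$ and $u^-Q$ are respectively holomorphic and antiholomorphic on $\R^2$. They vanish outside the disk, hence identically. So $U$ is a direct sum, and \eqref{bog} applies to each summand.
\end{proof}

\section{Confinement of the energy at self-dual coupling}\label{sec.conf}

In this section $\lambda=1$ and $s=r$. Formally, \eqref{stress} and \eqref{balance} show that $\int|x|^2e$ is nonincreasing up to an integrable error. This moment may be infinite, so we truncate it at a radius which grows with time. The error is controlled by the following decay estimate.

\begin{lem}\label{tail}
There is $K>0$ such that, for $R(t):=1+Kt$,
$$\int_{\{|x|>R(t)\}}e(\cdot,t)\le C\exp(-t).$$
\end{lem}

\begin{proof}
Let $h:=(e-C_0^{-2})^+$. Since $e$ is bounded, \eqref{gap} gives a constant $L$ with
$$(\partial_t-\Delta+1)e\le Lh.$$
In particular $(\partial_t-\Delta)h\le Lh$ weakly. The function $h$ is bounded and has compact support at $t=0$. By comparison, $h\le C\exp((L+1)t-x\cdot\nu)$ for every unit vector $\nu$. A second comparison, with the choice $\nu=x/|x|$ made at the end, gives
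$$e(x,t)\le\exp(-t)\,\big(\exp(t\Delta)e(\cdot,0)\big)(x)+C\exp((L+1)t-|x|).$$
The claim follows with $K:=L+3$.
\end{proof}

Fix a smooth nondecreasing function $\chi$ with $\chi(\tau)=\tau$ on $[0,1]$ and $\chi$ constant on $[2,\infty)$. Let $\varphi:=R^2\chi(|x|^2/R^2)$, with $R=R(t)$. On $\cb_R(0)$ we have $\varphi=|x|^2$, and elsewhere $|\dot\varphi|+|D^2\varphi|\le C(1+t)$. By \eqref{stress},
\begin{align*}
\frac d{dt}\int\varphi e&=\int\dot\varphi\,e-2\int\varphi|\dot U|^2-\int T_{jk}\,\partial_j\partial_k\varphi\\
&\le4\int_{\cb_R(0)}(|B|^2-|w|^2)+C(1+t)\int_{\{|x|>R\}}e.
\end{align*}
By Proposition \ref{disc} and Lemma \ref{tail}, the last line is bounded above by an integrable function of time. We have proved the first statement below, and the second follows from it by Lemma \ref{local}.

\begin{thm}\label{confine}
If $\lambda=1$ and $s=r$, then
$$\sup_{t\ge0}\int_{\R^2}\min\{|x|,R(t)\}^2\,e(x,t)\,dx<\infty.$$
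Moreover, for each $\rho\ge4$ and all $t$ large enough in terms of $\rho$,
\begin{equation}\label{tight}
\sup_{\{|x|>\rho\}}e+\int_{\{|x|>\rho\}}\big(e+|\nabla\Phi|^2\big)\le C\rho^{-2}.
\end{equation}
\end{thm}

\section{A gradient inequality along the flow}\label{sec.loj}

The goal of this section is the following estimate.

\begin{prop}\label{grad}
Let $U$ be as in Theorem \ref{thm.gl} or Theorem \ref{thm.na}. Every sequence $t_j\to\infty$ has a subsequence along which
$$E(U(t_j))-E_\infty\le C\sigma(t_j)^{1+\theta}$$
for some $C,\theta>0$.
\end{prop}

\subsection{The inequality near a static solution}
We use the \L ojasiewicz--Simon inequality in the following abstract form \cite{FM}. Let $\mathcal E$ be real analytic near $0$ in a Hilbert space $X$, with $\mathcal E'(0)=0$ and $\mathcal E''(0):X\to X^*$ Fredholm of index zero. Then there are $C,\theta>0$ such that $|\mathcal E(\phi)-\mathcal E(0)|\le C\|\mathcal E'(\phi)\|_{X^*}^{1+\theta}$ near $0$. Below, $E'(W)$ is the $L^2$ gradient of $E$ at $W$.

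\begin{lem}\label{loj}
Let $s=r$, and let $V$ be a static solution of finite energy. There are $C,\theta>0$ such that every smooth pair $W$ with $\|W-V\|_{H^1}$ small satisfies
$$|E(W)-E(V)|\le C\|E'(W)\|^{1+\theta}.$$
\end{lem}

\begin{proof}
Write $V=(u,A)$. The infinitesimal gauge action and its adjoint are
$$G\eta=(i\eta u,\nabla\eta),\qquad G^*(v,a)=-\nabla_ja_j+\tfrac1{2i}(vu^*-uv^*).$$
By \eqref{coer}, the operator $G^*G=-\Delta+\frac12\{uu^*,\cdot\}$ is an isomorphism from $H^2$ to $L^2$. By the implicit function theorem we may therefore assume, after a gauge transformation $\exp(i\eta)$ with $\eta$ small in $H^2$, that $G^*(W-V)=0$.

Let $\mathcal E(\phi):=E(V+\phi)+\|G^*\phi\|^2$, for $\phi=(v,a)\in H^1$. This is a continuous polynomial. Where $G^*\phi=0$, it has the same value and differential as $E$. Integrating by parts, the two cross terms containing $\nabla_ja_j$ cancel, and the quadratic part of $\mathcal E$ becomes
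$$\int_{\R^2}\Big(|\nabla\phi|^2+|au|^2+\tfrac\lambda4|vu^*+uv^*|^2+\tfrac14|vu^*-uv^*|^2+O(|\Phi|)|\phi|^2\Big).$$
Since $\Phi$ is bounded and tends to zero at infinity, this is the sum of a coercive and a compact form on $H^1$. Hence $\mathcal E''(0)$ is Fredholm of index zero, and the abstract inequality applies.
\end{proof}

\subsection{The self-dual case}

\begin{proof}[Proof of Proposition \ref{grad} for $\lambda=1$]
Up to a subsequence and changes of gauge, $U_j:=U(t_j)$ converges in $C^\infty_{loc}$ to a static solution $V$. By \eqref{tight}, $E(V)=E_\infty$. Also, outside a fixed disk, $|w_j|\le\frac14$ for large $j$, so that the unitary matrices $k_j:=(u_ju_j^*)^{-1/2}u_j$ are defined there. They converge locally smoothly to the corresponding matrix $k$ for $V$.

The gauge transformations $kk_j^*$ tend to the identity on a surrounding annulus, so they can be extended inside by cutting off their logarithms. After applying them, we still have local smooth convergence, and $k_j=k$ outside a larger disk. In the exterior trivialization in which $k=1$, we have $u_j=(1-2w_j)^{1/2}$ and $A_j=i\nabla^{A_j}k_j$. As $k_j$ is a smooth equivariant function of $u_j$, the fields $u_j-1$, $A_j$ and their first derivatives are bounded by $C(|\Phi_j|+|\nabla\Phi_j|)$. The same holds for $V$. Thus \eqref{tight} shows that $U_j-V\to0$ in $H^1$, and Lemma \ref{loj} concludes the proof.
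\end{proof}

\subsection{The type I case}
Let $r=s=1$ and $\lambda<1$. We do not know in advance that the energy is confined. Instead, we show that a nearly static pair made of several clusters has, up to admissible errors, less energy than the clusters have separately.

Where $u\ne0$, write $u=(1-f)\exp(i\vartheta)$ and $a:=d\vartheta-A$. Then $B=-\curl a$ and
\begin{equation}\label{density}
e=\Big(|df|^2+\lambda\big(f-\tfrac12f^2\big)^2\Big)+\Big(|\curl a|^2+(1-f)^2|a|^2\Big).
\end{equation}
This is a uniformly convex function of $(f,df,a,\curl a)$ as long as $|f|$ and $|a|$ are small. The second equation in \eqref{flow} reads $(1-f)^2a=d^\perp B+\dot A$, with $d^\perp B:=(\partial_2B,-\partial_1B)$. For $Y:=(f,B)$ and $M:=\operatorname{diag}(\lambda,1)$, set $\mathcal P(Y):=(-\Delta+M)Y-\mathcal N(Y)$, where
$$\mathcal N(Y):=\Big(\tfrac\lambda2(3f^2-f^3)+\frac{|dB|^2}{(1-f)^3},\ (2f-f^2)B+\frac{2\,df\cdot dB}{1-f}\Big).$$
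On the set $\{|f|\le\frac12\}$, the flow equations and \eqref{interp} give
\begin{equation}\label{residual}
|\mathcal P(Y)|\le C(|\dot U|+|\nabla\dot U|)\le C(\kappa)\sigma^{1-\kappa}.
\end{equation}
Conversely, if $\mathcal P(Y)=0$ on an open set, then $f$ and $a:=(1-f)^{-2}d^\perp B$ describe a static solution there.

\begin{proof}[Proof of Proposition \ref{grad} for $\lambda<1$]
\emph{Step 1: clusters.} By \eqref{gap}, a static solution with $0<E<\infty$ has $\max e\ge(2\lambda/C_0)^2$. By Lemma \ref{local}, its energy is then bounded away from zero. We can therefore extract nontrivial limits of translates of $U_j:=U(t_j)$ only finitely many times. Along a subsequence we obtain points $x^1_j,\dots,x^m_j$, with $m\ge0$, having the following properties. Their least mutual distance $d_j$ tends to infinity (we set $d_j=\infty$ if $m\le1$). The pairs $U_j(x^i_j+\cdot)$ converge locally, up to gauge, to nontrivial static solutions $V^i$. Finally,
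\begin{equation}\label{small}
\lim_{\rho\to\infty}\limsup_{j\to\infty}\sup_{\Omega_j(\rho)}e(U_j)=0,\qquad\text{where }\Omega_j(\rho):=\R^2\setminus\bigcup_i\cb_\rho(x_j^i).
\end{equation}
By Fatou's lemma, $\sum_iE(V^i)\le E_\infty$. By \eqref{bw} and the strong maximum principle, $|u|<1$ for each $V^i$.

Let $\theta$ be an exponent for which Lemma \ref{loj} holds at every $V^i$. Fix $\kappa>0$ with
\begin{equation}\label{kappa}
(1+\kappa)\sqrt\lambda<1-\kappa,\qquad(1-2\kappa)(1+\theta)>1+\kappa.
\end{equation}
We now fix $\rho$ large and consider only large $j$. We often omit the index $j$, and no constant depends on it. By \eqref{small} and interpolation, $a$ is as small as we wish in $C^0(\Omega(\rho))$, and $Y$ in $C^2(\Omega(\rho))$.

\emph{Step 2: the far field of one cluster.} Let $\zeta$ be a cutoff which vanishes outside $\Omega(\rho)$ and equals $1$ on $\Omega(\rho+\frac12)$. Let $\chi^i$ be a cutoff supported in $\cb_{\rho+1}(x^i)$ and equal to $1$ on $\cb_{\rho+1/2}(x^i)$. The sources $S^i:=\chi^i\mathcal P(\zeta Y)$ are small in $C^0$. We solve
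$$\mathcal P(Y^i)=S^i\quad\text{on }\R^2$$
for $Y^i=(f^i,B^i)$, by contraction in the norm
$$\sup_{\R^2}\Big(\omega^{\sqrt\lambda}(|f^i|+|df^i|)+\omega\,(|B^i|+|dB^i|)\Big),\qquad\omega(x):=\exp\big((1-\kappa)(|x-x^i|-\rho-1)^+\big).$$
This is possible for two reasons. The Green's function of $-\Delta+\mu$ and its gradient are integrable against $\exp((1-\kappa)\sqrt\mu|x|)$. Also, $\mathcal N$ is at least quadratic, with second component linear in $B$. The norm of $Y^i$ is at most $C\|S^i\|_{C^0}$, with $C$ independent of $\rho$. By elliptic regularity, the higher derivatives of $Y^i$ obey the same decay estimates, with larger constants.

The difference $Z:=\zeta Y-\sum_iY^i$ satisfies
\begin{align*}
(-\Delta+M)Z&=\Big[\mathcal N(\zeta Y)-\mathcal N\Big(\sum_iY^i\Big)\Big]+\Big[\mathcal N\Big(\sum_iY^i\Big)-\sum_i\mathcal N(Y^i)\Big]\\
&\quad+\Big(1-\sum_i\chi^i\Big)\mathcal P(Y).
\end{align*}
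The first term is bounded by a small multiple of $\|Z\|_{C^1}$. The second is bounded by products of two different $Y^i$ or their gradients, hence by $C\exp(-(1-\kappa)\sqrt\lambda\,d)$. The third is controlled by \eqref{residual}. Thus $\|Z\|_{C^1}\le C(\sigma+\exp(-\sqrt\lambda\,d))^{1-\kappa}$. Interpolating with the bounds on higher derivatives, we find for each fixed $R$
\begin{equation}\label{match}
\|Y-Y^i\|_{C^3(\cb_R(x^i)\setminus\cb_{\rho+1}(x^i))}\le C(R)\,\beta,\qquad\beta:=\big(\sigma+\exp(-\sqrt\lambda\,d)\big)^{1-2\kappa}.
\end{equation}

Since $|u|<1$ for $V^i$, it follows that $f^i\ge c>0$ on $\partial\cb_{\rho+2}(x^i)$. Outside this circle,
$$-\Delta f^i+\lambda(1-f^i)(1-\tfrac12f^i)f^i\ge0.$$
The maximum principle gives $f^i\ge0$, and then $-\Delta f^i+\lambda f^i\ge0$. Comparing with the Green's function of $-\Delta+\lambda$, we obtain
\begin{equation}\label{lower}
f^i(x)\ge c\exp\big(-(1+\kappa)\sqrt\lambda\,|x-x^i|\big)\quad\text{for }|x-x^i|\ge\rho+2.
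\end{equation}

\emph{Step 3: separating the clusters.} Set $a^i:=(1-f^i)^{-2}d^\perp B^i$. Let $W^i$ be the pair which equals $U_j$ on $\cb_{\rho+2}(x^i)$ and is described by $(f^i,a^i)$ outside $\cb_{\rho+3}(x^i)$. On the annulus between, we interpolate between $(f,a)$ and $(f^i,a^i)$ with a cutoff. We choose the gauge so that, outside $\cb_{\rho+1}(x^i)$, the phase of $W^i$ is that of $V^i(\cdot-x^i)$.

By \eqref{match} and the uniform exponential decay, $W^i(x^i+\cdot)-V^i\to0$ in $H^1$. The gradient $E'(W^i)$ equals $E'(U_j)$ on the inner disk and vanishes outside the outer one. On the annulus it is $O(\beta)$, by \eqref{match} and \eqref{interp}. Lemma \ref{loj} now gives
\begin{equation}\label{pieces}
\sum_iE(W^i)\le E_\infty+C\beta^{1+\theta}.
\end{equation}

\emph{Step 4: reassembling them.} Define a Lipschitz pair $\widetilde U$, with the same phase as $U_j$, as follows. On $\cb_{\rho+3}(x^i)$ it agrees with $W^i$ up to gauge. On $\Omega(\rho+3)$ it is described by
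$$\widetilde f:=\max_if^i,\qquad\widetilde a:=\sum_i\widetilde\chi^i a^i,$$
where $\widetilde\chi^i$ is a cutoff supported in $\cb_{d/2}(x^i)$ and equal to $1$ on $\cb_{d/2-1}(x^i)$. If $m=1$ no cutoff is made, and if $m=0$ we take $\widetilde f=0$ and $\widetilde a=0$. The definitions match, since $\widetilde f=f^i$ near $\partial\cb_{\rho+3}(x^i)$ by \eqref{lower}.

We compare energies on $\Omega(\rho+3)$, using the two brackets in \eqref{density}. Since $f^i\le\widetilde f<1$, the second bracket for $\widetilde U$ is at most the sum of those for the $W^i$, except on the annuli where the cutoffs vary. These contribute at most $Cd\exp(-(1-\kappa)d)$. The first bracket for $\widetilde U$ equals, almost everywhere, that of a single $W^i$. On the unit disk about the midpoint of two closest centers, \eqref{lower} shows that at least two of the $f^i$ exceed $c\exp(-(1+\kappa)\sqrt\lambda\,d/2)$. The potential energy of one of them is therefore saved. By the first condition in \eqref{kappa},
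\begin{equation}\label{gain}
E(\widetilde U)\le\sum_iE(W^i)-c\exp\big(-(1+\kappa)\sqrt\lambda\,d\big).
\end{equation}

Finally, $\widetilde U$ and $U_j$ differ only on $\Omega(\rho+2)$, where both lie in the range of convexity of \eqref{density}. There $|\widetilde U-U_j|=|(\widetilde f-f,\widetilde a-a)|$, so
$$E(\widetilde U)\ge E(U_j)-2\sigma\|\widetilde U-U_j\|+c\|\widetilde U-U_j\|^2\ge E(U_j)-C\sigma^2.$$
Combining this with \eqref{pieces} and \eqref{gain},
$$E(U_j)-E_\infty\le C\sigma^2+C\beta^{1+\theta}-c\exp\big(-(1+\kappa)\sqrt\lambda\,d\big).$$
By the second condition in \eqref{kappa}, the right-hand side is at most $C\sigma^{1+\kappa}$ for large $j$.
\end{proof}

\section{Convergence of the flow}\label{sec.conv}

\begin{proof}[Proof of Theorems \ref{thm.gl} and \ref{thm.na}]
Let $\delta(t):=E(U(t))-E_\infty$. If $\delta$ vanishes at some time, the flow is static from then on, so we assume $\delta>0$. There is $\theta\in(0,1)$ such that $\delta\le\sigma^{1+\theta}$ for all large $t$. Otherwise we would find $t_j\to\infty$ with $\delta(t_j)>\sigma(t_j)^{1+1/j}$, which contradicts Proposition \ref{grad} because $\sigma\to0$.

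Put $q:=(1+\theta)^{-1}\in(\frac12,1)$. From $\delta'=-2\sigma^2$ and $\delta^q\le\sigma$ we get
$$\delta'\le-2\delta^{2q},\qquad-(\delta^{1-q})'\ge2(1-q)\sigma.$$
Hence $\int_T^\infty\sigma\le CT^{-\gamma}$ for some $\gamma>0$. By H\"older's inequality,
$$\int_T^{2T}\sigma^{1-\kappa}\le CT^{\kappa-\gamma(1-\kappa)},$$
which is summable over dyadic $T$ when $\kappa$ is small. By \eqref{interp}, each $\|\nabla^k\dot U\|_{L^2\cap L^\infty}$ is thus integrable in time.

The same holds with the fixed connection $\nabla^0$ at time zero in place of $\nabla$. Indeed, if it holds for orders less than $k$, then $A(t)-A(0)$ is bounded in $C^{k-1}$, and so $|(\nabla^0)^k\dot U|\le C\sum_{l\le k}|\nabla^l\dot U|$. It follows that $U(t)-U(0)$ converges in every $H^k$ and every $C^k$. The limit $U_\infty$ of $U(t)$ is static, with degree $N$ and energy $E_\infty$. For $\lambda=1$ it is described by Theorem \ref{thm.static}. If moreover $r=1$, only one summand is present, and \eqref{bog} gives $E_\infty=2\pi|N|$.

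It remains to prove the exponential rate when $\lambda=1$ and $E_\infty=2\pi|N|$. At this point the energy is almost minimal, which is the regime studied for $r=1$ in \cite{DS,Zha}. We give the short argument for general $r$. Up to a reflection, $N\ge0$. With $\alpha:=D_+u$ and $\xi:=\xi_+$, formula \eqref{bog} reads $\delta=\|\alpha\|^2+\|\xi\|^2$. By \eqref{bu},
$$(\partial_t-\Delta)\alpha=-\alpha u^*u+(2\xi-w)\alpha.$$
Together with \eqref{bxi}, this gives
$$\frac12\delta'=-\|\nabla\alpha\|^2-\|\alpha u^*\|^2-\|\nabla\xi\|^2-\|\xi u\|^2+\int_{\R^2}\ang{(3\xi-w)\alpha,\alpha}.$$
For $U_\infty$ we have $\xi=0$ and $w=\frac12(\xi_++\xi_-)\ge0$, by \eqref{bog} and Proposition \ref{disc}. By uniform convergence, the last integral is at most $o(1)\|\alpha\|^2$. Then \eqref{coer} yields $\delta'\le-c\delta$ for large $t$. Since $\int_t^{t+1}\sigma^2\le\delta(t)$, estimate \eqref{interp} shows that $U(t)-U_\infty$ decays exponentially in every $H^k$.
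\end{proof}

\end{document}
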